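\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\let\geq\geqslant
\let\leq\leqslant
\let\si\sigma
\let\z\zeta
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{Nonabelian Hodge theory for matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study flat logarithmic connections on an arbitrary matroid, that is, representations of its holonomy Lie algebra. We prove that a connection is semisimple if and only if it has a pluriharmonic metric, and we establish a Bogomolov--Gieseker inequality and a Simpson correspondence with parabolic Higgs fields. We deduce the hard Lefschetz theorem and the Hodge--Riemann relations for the intersection cohomology of a matroid with coefficients in any semisimple connection. This extends the theorem of Adiprasito, Huh and Katz, and it applies to the Aomoto complexes of Falk, Schechtman and Varchenko.
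\end{abstract}

\maketitle

{\small\tableofcontents}

\section{Introduction}

We begin with the background of the problem.

\smallskip\noindent
{\it Cohomology of flat connections: two settings.}\\
(a) {\it Algebraic varieties.}
A semisimple local system on a smooth projective variety has a pluriharmonic metric. The metric turns it into a Higgs bundle and implies the hard Lefschetz theorem for its cohomology \cite{Co,Si}. Kashiwara conjectured an extension to local systems with singularities \cite{Ka}. It includes hard Lefschetz for intersection cohomology and semisimplicity of the graded nearby cycles. This theory was developed by Sabbah and Mochizuki \cite{Sa,M1,M2}, and it rests on the asymptotic analysis of harmonic bundles.
\\
(b) {\it Arrangements and matroids.}
Consider a flat connection $d+\sum_eP_e\,d\log f_e$ on the complement of a hyperplane arrangement. Falk, Schechtman and Varchenko \cite{FSV} computed the intersection cohomology of certain such connections by a finite-dimensional Aomoto complex, built from the strata of a blow-up. They identified the $\mathfrak{sl}_2$ BGG resolution inside this complex. Another finite-dimensional model is given in \cite{KV}.

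The flatness equations and the Aomoto complex depend only on the matroid of the arrangement. They make sense for non-realizable matroids, where there is no variety and no local system. For the trivial connection the cohomology of the complex is the Chow ring of the matroid, whose Hodge theory is due to Adiprasito, Huh and Katz \cite{AHK}. One is led to ask whether the theorems in (a) hold for all matroids and all semisimple connections.

\smallskip\noindent
{\it Pluriharmonic metrics from quivers.}\\
We show that they do. The central statement is the following. {\it If $(P_e)$ is a semisimple flat connection on a matroid, then there are a Hermitian metric and Hermitian operators $Q_e$ such that the operators}
$$
P_e+\z Q_e-\z^2P_e^*
$$
{\it form a flat connection for every $\z\in\C$.} This appears to be new even for the braid arrangement.

The operator $Q_e$ is determined by $P_e$ and the metric. The metric solves the equation $\sum_eQ_e=0$, which is the moment map equation of a star-shaped quiver and does not involve the matroid. Flatness is then forced by a trace inequality for two commuting operators, played against the Hodge index theorem of \cite{AHK}. All spaces in the proof are finite-dimensional.

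For matroids of rank two there are no flatness equations beyond $\sum P_e=0$. Our construction is then the hyperk\"ahler rotation of a star-shaped quiver variety \cite{Na,KS,CB}. That such varieties are limits of Hitchin's moduli spaces is shown, for bundles of rank two, in \cite{HHM,FY}. In higher dimension the closest earlier work is that of de Borbon and Panov \cite{BP}. They use the Kempf--Ness theorem and a trace inequality to prove a Miyaoka--Yau inequality for complex arrangements, and to construct a flat Dunkl connection in the case of equality. In our terms, they treat the zero Higgs field with the filtrations given by a realization of the matroid. Other borrowed ideas are credited where they are used.

\smallskip
Section \ref{s:conn} introduces flat connections and Higgs fields on a matroid. Section \ref{s:quiv} collects facts about metrics on quivers. In Section \ref{s:leg} we construct the operators $Q_e$ and prove the trace inequality.

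Section \ref{s:harm} contains the first main result, Theorem \ref{t:main}. It gives the Bogomolov--Gieseker inequality and the existence of pluriharmonic metrics. From it we derive the Simpson correspondence and a hyperk\"ahler structure on moduli spaces of flat connections.

In Section \ref{s:IH} we define intersection cohomology and compare it with the Aomoto complex of \cite{FSV}. The second main result, Theorem \ref{t:HL}, gives the hard Lefschetz theorem and the Hodge--Riemann relations. In Section \ref{s:near} we prove semisimplicity of the graded nearby cycles along a flat. We do not treat the decomposition theorem for direct images.

\section{Flat connections on a matroid}
\label{s:conn}

\subsection{Chow rings}

Let $M$ be a simple matroid of rank $n+1\geq2$ on a set $E$. By a {\it flat} we mean a nonempty proper flat, and we regard the elements of $E$ as flats. A {\it chain} is a set of pairwise comparable flats, possibly empty.

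The Chow ring $A=\oplus_{i=0}^nA^i$ is the commutative $\R$-algebra with a generator $x_F$ for each flat. The relations are $x_Fx_G=0$ for incomparable $F,G$, and $\sum_{F\ni e}x_F=\sum_{F\ni e'}x_F$ for $e,e'\in E$. Thus
\begin{equation}\label{lin}
\sum_Fy_Fx_F=0\quad\Longleftrightarrow\quad \sum_{e\in E}y_e=0\ \text{ and }\ y_F=\sum_{e\in F}y_e\ \text{ for all }F.
\end{equation}
For a chain $\si$ put $x_\si=\prod_{F\in\si}x_F$ and $n_\si=n-|\si|$. The ring $A(\si)=A/\operatorname{Ann}(x_\si)$ is the Chow ring of the star of $\si$ in the Bergman fan. The isomorphism $\deg:A^n\to\R$ sends $x_\si$ to $1$ for every maximal chain. We extend it by zero to the other degrees.

A class $\ell=\sum z_Fx_F$ is {\it ample} if $z$ is a strictly submodular function on the subsets of $E$ with $z_\emptyset=z_E=0$.

\begin{thm}[\cite{AHK}, see also \cite{ADH}]\label{t:AHK}
Let $\ell$ be ample, $\si$ a chain, and $2i\leq n_\si$. Then $\ell^{n_\si-2i}:A^i(\si)\to A^{n_\si-i}(\si)$ is bijective. If $y\in A^i(\si)$ is nonzero and $\ell^{n_\si-2i+1}y=0$, then $(-1)^i\deg(x_\si y^2\ell^{n_\si-2i})>0$.
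\end{thm}

Fix an ample class $\ell$ and put
$$
c_F=\deg(x_F\ell^{n-1}),\qquad c_{FG}=\deg(x_Fx_G\ell^{n-2}),
$$
with $c_{FG}=0$ if $n=1$. Then $c_F>0$. For $F\neq G$ the number $c_{FG}$ is positive if $F,G$ are comparable, and zero otherwise.

\subsection{Flat connections}

A {\it flat connection} on $M$ is a finite-dimensional complex vector space $W$ with operators $P_e$, $e\in E$, such that
$$
\sum_{e\in E}P_e=0,\qquad [P_e,P_F]=0\quad\text{if }e\in F\text{ and }F\text{ has rank two}.
$$
Here $P_F=\sum_{e\in F}P_e$ is the {\it residue} at $F$. If $M$ is realized by linear forms $f_e$, these equations say that $d+\sum P_e\,d\log f_e$ is a flat connection on the complement of the projective arrangement.

If $e\in G$, the flats of rank two between $e$ and $G$ partition $G-e$, so $[P_e,P_G]=0$. By \eqref{lin}, a flat connection is therefore the same as a family $(P_F)$ with
\begin{equation}\label{flat}
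\sum_Fx_F\otimes P_F=0,\qquad [P_F,P_G]=0\quad\text{for comparable }F,G.
\end{equation}
In particular,
\begin{equation}\label{cP}
\sum_Fc_FP_F=0,\qquad \sum_Fc_{FG}P_F=0\quad\text{for every }G.
\end{equation}
The connection is {\it semisimple} if $W$ is a semisimple module over the algebra generated by the $P_e$.

\begin{rem}
Non-realizable matroids can have irreducible connections of every rank. In a projective plane of order $q$, fix a point $o$, and attach to the $q+1$ lines through $o$ arbitrary operators $X_0,\dots,X_q$ with sum zero. Put $P_o=0$, and $P_e=X_i$ for the other points $e$ of the $i$-th line. This connection is flat.
\end{rem}

\subsection{Filtrations and stability}

A {\it filtration} of $W$ is a decreasing family of subspaces $\Phi^t$, $t\in\R$, with $\Phi^t=\cap_{s<t}\Phi^s$, equal to $W$ for $t\ll0$ and to $0$ for $t\gg0$. Put $\gr^t_\Phi=\Phi^t/\Phi^{>t}$ and
$$
|\Phi|=\sum_tt\dim\gr^t_\Phi,\qquad
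(\Phi,\Phi')=\sum_{s,t}st\dim\gr^s_\Phi\gr^t_{\Phi'}.
$$
The filtration is {\it trivial} if $\gr^0_\Phi=W$. A {\it filtered operator} is a pair $(N,\Phi)$ in which $N\in\End W$ preserves $\Phi$. When no filtration is specified, we use the trivial one. Two filtered operators {\it commute} if the operators commute and each of them preserves both filtrations.

Consider a finite family of filtered operators $(N_a,\Phi_a)$ on $W$, with weights $c_a>0$. The {\it degree} of a subspace $U$ is $\sum_ac_a|\Phi_a\cap U|$. The family is {\it stable} if $W$ has degree zero and every proper nonzero subspace invariant under all $N_a$ has negative degree. A direct sum of stable families is {\it polystable}. For trivial filtrations, polystable means semisimple.

A {\it filtered connection} on $M$ is a flat connection with filtrations $\Phi_F$ such that $(P_F,\Phi_F)$ and $(P_G,\Phi_G)$ are commuting filtered operators whenever $F\subseteq G$. Its stability refers to the weights $c_F$. We put
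$$
\ch_2=\frac12\sum_{F,G}c_{FG}\,(\Phi_F,\Phi_G).
$$
A filtered connection in which all $P_F$ are nilpotent is called a {\it Higgs field}. In the realizable case $\sum P_e\,d\log f_e$ is then a parabolic Higgs field on the trivial bundle over the wonderful compactification.

\section{Metrics on representations of quivers}
\label{s:quiv}

\subsection{The moment map equation}

Let $V=\oplus V_i$ be a representation of a quiver. We regard its arrows $x$ as operators on $V$. Hermitian metrics on the $V_i$ define the operator $\mu=\sum_x[x,x^*]$. We write $\|x\|^2=\tr xx^*$. If $\pi$ is the orthogonal projection onto a subrepresentation $U$, then
\begin{equation}\label{sub}
\tr(\pi\mu)=\sum_x\|\pi x(1-\pi)\|^2 .
\end{equation}
So if $\tr(\pi\mu)\leq0$, then $U^\perp$ is also a subrepresentation.

\begin{thm}[\cite{Ki}; for real parameters see \cite{AG}]\label{t:King}
Let $\chi_i\in\R$ and $\chi(U)=\sum\chi_i\dim U_i$. Call $U$ stable if $\chi(U)=0$ and $\chi$ is positive on its proper nonzero subrepresentations. A metric with $\mu|_{V_i}=\chi_i$ for all $i$ exists if and only if $V$ is a direct sum of stable representations. It is unique up to an automorphism of $V$.
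\end{thm}

We need a version with boundary conditions. Suppose that the metric is prescribed at some vertices, which we call {\it fixed}. At the other, {\it free}, vertices consider the equations
\begin{equation}\label{free}
\mu|_{V_i}=-\kappa_i,\qquad\text{where }\kappa_i\geq0.
\end{equation}

\begin{lem}\label{l:KN}
Suppose that every free $V_i$ is mapped injectively to a fixed space by some path.
\begin{enumerate}
\item[(i)] Equations \eqref{free} hold for some limit of representations obtained from $V$ by base changes at the free vertices.
\item[(ii)] Suppose also that $V$ is generated by the fixed spaces and the spaces with $\kappa_i>0$. Then $V$ itself has exactly one metric satisfying \eqref{free}.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the function $f=\sum_x\|x\|^2+\sum_i\kappa_i\log\det h_i$ of the metrics $h_i$ at the free vertices. Along a geodesic $he^{ts}$ its first derivative is $\tr s(\mu+\kappa)$ and its second derivative is $\sum\|[s,x]\|^2$. The latter is positive for $s\ne0$, by the injectivity assumption. So the solutions of \eqref{free} are the critical points of $f$, and there is at most one.

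Put $R=1+\sum\|x\|^2$. Injectivity gives $h_i\geq cR^{-k}$ for some constants $c,k>0$. Hence $f\geq R-c'\log R-c'$ for some $c'$. Along a minimizing sequence, therefore, $R$ is bounded and the $h_i$ are bounded from below. If $\kappa_i>0$, then $\det h_i$ is bounded from above, and so is $h_i$. In case (ii) it follows that all $h_i$ are bounded, and the minimum is attained.

In general, write the arrows in orthonormal bases along the minimizing sequence, keeping the bases at the fixed vertices. The matrices are bounded, so a subsequence converges. The limit satisfies
$$
\sum\|e^{s/2}xe^{-s/2}\|^2+\tr(s\kappa)\geq\sum\|x\|^2
$$
for every Hermitian $s$ supported at the free vertices. Differentiating at $s=0$ gives \eqref{free}.
\end{proof}

\subsection{Pairs of operators}

For operators $u,v$ on a Hermitian space put
$$
u(\z)=u+\z v^*,\qquad v(\z)=v-\z u^*.
$$
Then $[v(\z),u(\z)]=[v,u]+\z\mu-\z^2[v,u]^*$, where $\mu=[u,u^*]+[v,v^*]$. For operator polynomials $X(\z),Y(\z)$, let $\langle X,Y\rangle$ denote the coefficient of $\z^2$ in $\tr X(\z)Y(\z)$.

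Identities of the following kind are familiar from ADHM constructions, cf.\ \cite{Ne}.

\begin{lem}\label{l:sq}
Suppose that $u,v$ commute with $u',v'$. Then
$$
\big\langle[v(\z),u(\z)],\,[v'(\z),u'(\z)]\big\rangle\geq0,
$$
with equality if and only if $u(\z),v(\z)$ commute with $u'(\z),v'(\z)$ for all $\z$.
\end{lem}

\begin{proof}
Put $\alpha=[u,u'^*]$, $\alpha'=[v,v'^*]$, $\beta=[u,v'^*]$, $\beta'=[v,u'^*]$. The identity $\tr[a,b][c,d]=\tr[a,c][b,d]-\tr[a,d][b,c]$ gives
$$
\tr\mu\mu'=\|\alpha\|^2+\|\alpha'\|^2+\|\beta\|^2+\|\beta'\|^2,\qquad
\tr[v,u][v',u']^*=\tr\beta'\beta-\tr\alpha'\alpha.
$$
So the expression in the lemma equals $\|\alpha+\alpha'^*\|^2+\|\beta-\beta'^*\|^2$. Each of the four commutators in question is $\pm\z$ times $\alpha+\alpha'^*$, or $\beta-\beta'^*$, or the adjoint of one of these.
\end{proof}

For real $s$, the {\it rotation} of $(u,v)$ is the pair $(u(s),v(s))/\sqrt{1+s^2}$. It transforms each of the polynomials $v(\z)u(\z)$ and $u(\z)v(\z)$ by the rule
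\begin{equation}\label{rot}
(R_sX)(\z)=\frac{(1-s\z)^2}{1+s^2}\,X\Big(\frac{s+\z}{1-s\z}\Big).
\end{equation}
We have $R_{-s}=R_s^{-1}$.

\section{The quadratic polynomial of a filtered operator}
\label{s:leg}

\subsection{Legs}
\label{ss:leg}

A {\it list} is a sequence of polynomials
$$
\xi_j(\z)=\xi_j+\z\eta_j-\z^2\bar\xi_j,\qquad j=1,\dots,m,
$$
with $\xi_j\in\C$ and real $\eta_1\leq\dots\leq\eta_m$. Put $\xi_0=\eta_0=0$, and for $0\leq j<m$ put
$$
\delta_j(\z)=\xi_j(\z)-\xi_{j+1}(\z),\qquad\kappa_j=\eta_{j+1}-\eta_j.
$$
A {\it leg} on a Hermitian space $W$ consists of Hermitian spaces $V_0=W,V_1,\dots,V_m=0$ and maps $u:V_{j-1}\to V_j$, $v:V_j\to V_{j-1}$ such that
\begin{equation}\label{leg}
[v(\z),u(\z)]=\delta_j(\z)\quad\text{on }V_j,\qquad 0<j<m.
\end{equation}
The {\it polynomial} of the leg is the operator $X(\z)=v(\z)u(\z)+\xi_1(\z)$ on $W$. By induction on $j$,
\begin{equation}\label{tri}
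(X(\z)-\xi_j(\z))\,v(\z)^{j-1}=v(\z)^ju(\z)\quad\text{on }V_{j-1}.
\end{equation}

Suppose that the maps $v$ are injective. For small $\z$ the subspaces $v(\z)^jV_j$ form a flag in $W$ that depends continuously on $\z$. By \eqref{tri}, $X(\z)$ acts on its successive quotients by the scalars $\xi_j(\z)$. Define a filtration by
$$
\Phi^t(\z)=v(\z)^jV_j,\qquad j=\#\{i\geq1\ |\ \eta_i<t\}.
$$
For small $\z\neq0$, distinct polynomials of the list take distinct values. Then $\Phi^t(\z)$ is the sum of the generalized eigenspaces of $X(\z)$ for the eigenvalues $\xi_i(\z)$ with $\eta_i\geq t$. Letting $\z\to0$ we obtain:
\begin{enumerate}
\item[$(*)$] The filtration $\Phi(0)$ is determined by $X(\z)$. It is preserved by $Y(0)$ for every polynomial $Y(\z)$ that commutes with $X(\z)$.
\end{enumerate}

Now let $(N,\Phi)$ be a filtered operator on $W$. Choose a list such that, for every $t$, the product of the $N-\xi_j$ with $\eta_j=t$ annihilates $\gr^t_\Phi$. Put
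$$
W_0=W,\qquad W_j=(N-\xi_j)W_{j-1}+\Phi^{>\eta_j}.
$$
These subspaces refine $\Phi$, and $W_m=0$. Let $v:W_j\to W_{j-1}$ be the inclusion, and let $u=N-\xi_j:W_{j-1}\to W_j$. Then \eqref{leg} holds at $\z=0$, and it holds for all $\z$ exactly when \eqref{free} holds.

Each nonzero $\Phi^{>\eta_j}$ is some $W_k$ with $k\geq j$ and $\kappa_k>0$. So the representation is generated by $W$ and the $W_k$ with $\kappa_k>0$. By Lemma \ref{l:KN}(ii) there are unique metrics on $W_1,W_2,\dots$ that make it a leg. We call it the {\it standard leg} of $(N,\Phi)$ and write its polynomial as
$$
N(\z)=N+\z Q-\z^2N^*.
$$
The operator $Q$ is Hermitian. It depends on $N$, $\Phi$ and the metric on $W$. We show in Corollary \ref{c:list} that it does not depend on the list.

\begin{lem}\label{l:rec}
The polynomial of any leg is the polynomial of a standard leg with the same list.
\end{lem}

\begin{proof}
Let $K$ be the largest subrepresentation with $K_0=0$. The trace of $\mu$ on $K$ is $-\sum_{j>0}\kappa_j\dim K_j\leq0$. By \eqref{sub} we may split off $K$, and so assume $K=0$.

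If $w\in V_j$, $j>0$, and $vw=0$, then the vectors $u^kw$, $k\geq 0$, span a subrepresentation, by \eqref{leg} at $\z=0$. Hence $w=0$, and the maps $v$ are injective. Identify $V_j$ with $v^jV_j\subset W$, and put $N=X(0)$, $\Phi=\Phi(0)$. By \eqref{tri}, $u=N-\xi_j$ on $V_{j-1}$.

The spaces $W_j$ of $(N,\Phi)$ form a subrepresentation $U$, and $W_j=V_j$ if $j=0$ or $\kappa_j>0$. So $\mu$ vanishes on $U^\perp$. Since $\tr\mu=0$, formula \eqref{sub} shows that $U^\perp$ is a subrepresentation. It lies in $K=0$.
\end{proof}

\subsection{The trace inequality}

For an operator $N$, let $N^\flat$ be the operator that acts by $\bar\lambda$ on the generalized $\lambda$-eigenspace of $N$, for each $\lambda$. It is a polynomial in $N$.

\begin{thm}\label{t:ineq}
Let $(N,\Phi)$ and $(N',\Phi')$ be commuting filtered operators on a Hermitian space. Then, for any choice of lists,
$$
\varepsilon:=\langle N(\z),N'(\z)\rangle-(\Phi,\Phi')+2\re\tr(NN'^\flat)\ \geq\ 0.
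$$
Equality holds if and only if $N(\z)$ and $N'(\z)$ commute for all $\z$.
\end{thm}

\begin{proof}
Let $W_i$ and $W'_j$ be the spaces of the two standard legs. Put $W_{ij}=W_i\cap W'_j$ and $V=\oplus_{i,j\geq0}W_{ij}$. The operators $u,v$ act on $V$ by changing $i$, and $u',v'$ act by changing $j$. The first pair commutes with the second.

Fix the metrics of the two legs at the vertices with $ij=0$. At the vertices with $i,j>0$ impose $\mu+\mu'=-\kappa_i-\kappa'_j$, and replace $V$ by the limit given by Lemma \ref{l:KN}(i). This leaves the two legs unchanged. It also preserves the commutation of the two pairs, the relations $[v,u]=\delta_i(0)$ for $i>0$, and the relations $[v',u']=\delta'_j(0)$ for $j>0$.

Let $\delta(\z)$ and $\delta'(\z)$ act on $W_{ij}$ by $\delta_i(\z)$ and $\delta'_j(\z)$. Put
$$
Y=[v(\z),u(\z)]-\delta(\z),\qquad Y'=[v'(\z),u'(\z)]-\delta'(\z).
$$
On $W_{00}$ we have $Y=N(\z)$ and $Y'=N'(\z)$. At the other vertices with $ij=0$, one of $Y,Y'$ vanishes. On the sum of the remaining spaces, $Y=\z S=-Y'$ with $S$ Hermitian. Hence $\langle Y,Y'\rangle=\langle N(\z),N'(\z)\rangle-\|S\|^2$.

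On the other hand, $\delta'(\z)$ commutes with $u(\z)$ and $v(\z)$, so $\tr\delta'(\z)[v(\z),u(\z)]=0$. The same holds with the two pairs interchanged. Therefore
\begin{equation}\label{grid}
\langle N(\z),N'(\z)\rangle-\langle\delta,\delta'\rangle
=\|S\|^2+\big\langle[v(\z),u(\z)],\,[v'(\z),u'(\z)]\big\rangle .
\end{equation}

The space $W$ has a filtration with quotients $W_{i-1,j-1}/(W_{i,j-1}+W_{i-1,j})$, on which $N$ and $N'$ act by $\xi_i$ and $\xi'_j$. Let $d_{ij}$ be their dimensions. Summation by parts gives
$$
\tr\delta(\z)\delta'(\z)=\sum_{i,j\geq1}d_{ij}\,\xi_i(\z)\xi'_j(\z),
\qquad\text{so}\qquad
\langle\delta,\delta'\rangle=(\Phi,\Phi')-2\re\tr(NN'^\flat).
$$
Thus the left side of \eqref{grid} is $\varepsilon$. By Lemma \ref{l:sq}, $\varepsilon\geq0$, and $\varepsilon=0$ implies that $N(\z)$ and $N'(\z)$ commute.

Conversely, suppose that they commute. The dimensions of their joint generalized eigenspaces are constant for small $\z\ne0$. Computing $\tr N(\z)N'(\z)$ and $\tr NN'^\flat$ from the joint spectrum, we get
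$$
\langle N(\z),N'(\z)\rangle=(\Phi(\z_0),\Phi'(\z_0))-2\re\tr(NN'^\flat)
$$
for small $\z_0\neq0$. Summation by parts also gives $(\Phi,\Phi')=\sum_{i,j\geq0}\kappa_i\kappa'_j\dim(W_i\cap W'_j)$, and likewise for the flags at $\z_0$. The terms with $ij=0$ do not depend on $\z_0$. The other terms have nonnegative coefficients, and the dimension of an intersection is upper semicontinuous. Hence $(\Phi(\z_0),\Phi'(\z_0))\leq(\Phi,\Phi')$, that is, $\varepsilon\leq0$.
\end{proof}

\begin{cor}\label{c:list}
The operator $Q$ does not depend on the list.
\end{cor}

\begin{proof}
Let $Q,Q'$ come from two lists for $(N,\Phi)$. The number $\varepsilon$ vanishes for the pairs $(Q,Q)$ and $(Q',Q')$, and is nonnegative for $(Q,Q')$. So $\tr(Q-Q')^2\leq0$.
\end{proof}

For trivial filtrations we use lists with all $\eta_j=0$. Then $W_i=p_i(N)W$, where $p_i(z)=(z-\xi_1)\cdots(z-\xi_i)$.

\begin{lem}\label{l:grid}
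Let $N,N'$ have trivial filtrations, and suppose that $N(\z)$ and $N'(\z)$ commute. Then the spaces $W_{ij}=p_i(N)p'_j(N')W$ have metrics, with the given metric on $W_{00}$, such that:
\begin{enumerate}
\item[(i)] for fixed $j$ they form the standard leg of $N$ on $W_{0j}$, and for fixed $i$ they form the standard leg of $N'$ on $W_{i0}$;
\item[(ii)] $u(\z),v(\z)$ commute with $u'(\z),v'(\z)$.
\end{enumerate}
\end{lem}

\begin{proof}
Repeat the derivation of \eqref{grid} for these spaces. They are generated by $W_{00}$, so Lemma \ref{l:KN}(ii) applies and no limit is needed. We have $\sum_i\delta_i(0)\dim W_{ij}=-\tr(N|W_{0j})$. Summing by parts over $j$ gives $\langle\delta,\delta'\rangle=-2\re\tr(NN'^\flat)$. So the left side of \eqref{grid} is again $\varepsilon$, which is zero. The equality $S=0$ gives (i), and Lemma \ref{l:sq} gives (ii).
\end{proof}

\subsection{Stars}

\begin{lem}\label{l:star}
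A family of filtered operators $(N_a,\Phi_a)$ with weights $c_a>0$ is polystable if and only if $W$ has a metric with $\sum_ac_aQ_a=0$. This metric is unique up to an automorphism of the family.
\end{lem}

\begin{proof}
Join the representations $(W_{a,j})$ of Section \ref{ss:leg} at the common vertex $W$, and multiply the arrows of the $a$-th one by $\sqrt{c_a}$. Put $\chi=-\sum c_a\eta_{a,1}$ at the center and $\chi=-c_a\kappa_{a,j}$ at the vertex $(a,j)$. The equation $\mu=\chi$ says that all legs are standard and $\sum c_aQ_a=0$.

Let $U\subset W$ be invariant. The spaces $U\cap W_{a,j}$ form a subrepresentation, on which $\chi$ equals minus the degree of $U$. Every subrepresentation with center $U$ lies in this one and has at least as large a value of $\chi$. If $U=W$ and the values are equal, then the subrepresentation contains the spaces with $\kappa_{a,j}>0$, and so it is everything.

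Hence the star is stable if and only if the family is stable. Direct sum decompositions of the star and of the family correspond to each other. Now apply Theorem \ref{t:King}.
\end{proof}

\section{Pluriharmonic metrics}
\label{s:harm}

\subsection{Existence}

Let $(W,P,\Phi)$ be a filtered connection on $M$. A Hermitian metric on $W$ gives, for each flat $F$, the polynomial
$$
P_F(\z)=P_F+\z Q_F-\z^2P_F^*
$$
of the filtered operator $(P_F,\Phi_F)$. We call the metric {\it pluriharmonic} if the $P_F(\z)$ satisfy \eqref{flat} for every $\z\in\C$. Note that $Q_F$ is a nonlinear function of $P_F$, so even the equality $Q_F=\sum_{e\in F}Q_e$ is a condition on the metric.

\begin{thm}\label{t:main}
Let $(W,P,\Phi)$ be a filtered connection on a matroid.
\begin{enumerate}
\item[(i)] If it is polystable, then $\ch_2\leq0$.
\item[(ii)] It has a pluriharmonic metric if and only if it is polystable and $\ch_2=0$. The metric is unique up to an automorphism.
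\end{enumerate}
In particular, a flat connection has a pluriharmonic metric if and only if it is semisimple.
\end{thm}

\begin{proof}
Take any metric and put $\Theta=\sum_Fx_F\otimes Q_F$. For comparable $F,G$ let $\varepsilon_{FG}\geq0$ be the number of Theorem \ref{t:ineq}. By that theorem $\varepsilon_{FF}=0$, and the metric is pluriharmonic if and only if $\Theta=0$ and all $\varepsilon_{FG}=0$. We have
$$
\tr Q_FQ_G=(\Phi_F,\Phi_G)+\varepsilon_{FG}+2\re\tr P_F(P_G^*-P_G^\flat).
$$
Multiply by $c_{FG}$ and sum over $F,G$. The last term disappears by \eqref{cP}, and we get
\begin{equation}\label{boch}
2\ch_2=\sum_{F,G}c_{FG}\tr Q_FQ_G-2\sum_{F\subsetneq G}c_{FG}\,\varepsilon_{FG}.
\end{equation}

Suppose that the connection is polystable. By Lemma \ref{l:star} choose a metric with $\sum c_FQ_F=0$, that is, $\ell^{n-1}\Theta=0$. If $n=1$, then $\Theta=0$ and the metric is pluriharmonic.

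Let $n\geq2$. Let $y_k\in A^1$ be the coordinates of $\Theta$ in an orthonormal basis of the space of Hermitian operators. Then $\ell^{n-1}y_k=0$, and the first sum in \eqref{boch} equals $\sum_k\deg(y_k^2\ell^{n-2})$. By Theorem \ref{t:AHK} it is negative unless $\Theta=0$. The coefficients $c_{FG}$ in the second sum are positive. So $\ch_2\leq0$, with equality exactly when the metric is pluriharmonic.

Conversely, a pluriharmonic metric satisfies $\sum c_FQ_F=0$. Lemma \ref{l:star} gives polystability and uniqueness, and \eqref{boch} gives $\ch_2=0$.
\end{proof}

The definition of a pluriharmonic metric does not involve $\ell$. So the condition in (ii) is independent of $\ell$.

\subsection{Flat connections and Higgs fields}

\begin{thm}\label{t:corr}
On any matroid there is a canonical bijection between the isomorphism classes of
\begin{enumerate}
\item[(a)] semisimple flat connections whose residues $P_F$ have real eigenvalues, and
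\item[(b)] polystable Higgs fields with $\ch_2=0$.
\end{enumerate}
It respects direct sums. In terms of a pluriharmonic metric, it sends $(P_F)$ to the Higgs field with residues $\varphi_F=\frac12(P_F-P_F^*-Q_F)$. The filtration at $F$ jumps at twice the eigenvalues of $P_F$.
\end{thm}

\begin{proof}
Take a connection as in (a) with a pluriharmonic metric. For each $P_F$ choose a list $\xi_j(\z)=\xi_j(1-\z^2)$ with $\xi_1\leq\xi_2\leq\cdots$. We have $R_{-1}(1-\z^2)=2\z$. So the rotation with $s=-1$ turns the standard leg into a leg with the list $2\xi_j\z$.

By Lemma \ref{l:rec}, $R_{-1}P_F(\z)$ is the polynomial of a filtered operator $(\varphi_F,\Phi_F)$, where $\varphi_F=P_F(-1)/2$ is nilpotent. By \eqref{rot} these polynomials satisfy \eqref{flat} for all $\z$. By $(*)$ the filtration $\Phi_F$ is determined by the polynomial, and it is preserved by $\varphi_G$ for $G$ comparable with $F$. We obtain a Higgs field for which the same metric is pluriharmonic.

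Conversely, take a Higgs field with a pluriharmonic metric, and choose lists of the form $\eta_j\z$. The rotation with $s=1$ gives legs with the lists $\eta_j(1-\z^2)/2$. By Lemma \ref{l:rec} we obtain a flat connection with real eigenvalues, trivial filtrations and a pluriharmonic metric.

The two constructions are inverse to each other and respect orthogonal sums. Theorem \ref{t:main}(ii) finishes the proof.
\end{proof}

\subsection{Moduli of flat connections}

Fix conjugacy classes $\mathcal O_e\subset\End W$, $e\in E$. Let $\mathcal M$ be the space of irreducible families $(P_e)\in\prod\mathcal O_e$ with $\sum P_e=0$, up to conjugation. It is a holomorphic symplectic manifold. The legs of the $P_e$ identify it with the locus of simple representations in a star-shaped quiver variety \cite{CB}. So $\mathcal M$ is hyperk\"ahler \cite{Na}, and its points are the stars of standard legs with $\sum_eP_e(\z)=0$, up to unitary equivalence. Let $\mathcal Z\subset\mathcal M$ be the reduced subvariety of flat connections on $M$.

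\begin{thm}\label{t:hk}
The smooth locus of $\mathcal Z$ is a hyperk\"ahler submanifold of $\mathcal M$. In particular it is symplectic, and every irreducible component of $\mathcal Z$ has even complex dimension.
\end{thm}

\begin{proof}
Order the lists so that $\re\xi_j$ increases, and fix $s\in(-1,0)$. Let $I_s$ be the complex structure on $\mathcal M$ induced by the coordinates $u(s),v(s)$. The set $\mathcal Z_s$ of points at which $(P_e(s))$ is flat is analytic for $I_s$. We claim that $\mathcal Z_s=\mathcal Z$.

A pluriharmonic metric satisfies $\sum_eQ_e=0$. So at a point of $\mathcal Z$ the given metric is pluriharmonic, by Theorem \ref{t:main} and the uniqueness in Lemma \ref{l:star}. Thus $\mathcal Z\subset\mathcal Z_s$.

Take a point of $\mathcal Z_s$ and rotate its legs by $s$. The new lists satisfy $\eta'_j=r\re\xi'_j$ with $r=-4s/(1-s^2)>0$, and the $\eta'_j$ increase. By Lemma \ref{l:rec}, $R_sP_e(\z)$ is the polynomial of a filtered operator $(P'_e,\Phi_e)$. Here $(P'_e)$ is flat, and $\Phi^t_e$ is the sum of the generalized eigenspaces of $P'_e$ with $r\re\lambda\geq t$. Define $\Phi_F$ from $P'_F$ by the same rule. This gives a filtered connection.

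For an invariant subspace $U$ we have $|\Phi_F\cap U|=r\re\tr(P'_F|U)$. So $U$ has degree zero, both for the weights $c_F$ and for the family indexed by $E$ with weights $1$. In both cases polystable means semisimple. Since $\sum_eQ'_e=0$, Lemma \ref{l:star} shows that $(P'_e)$ is semisimple.

For comparable flats $(\Phi_F,\Phi_G)=r^2\re\tr(P'_FS_G)$, where $S_G$ acts by $\re\lambda$ on the generalized $\lambda$-eigenspace of $P'_G$. So $\ch_2=0$ by \eqref{cP}. As before, Theorem \ref{t:main} and Lemma \ref{l:star} show that the given metric is pluriharmonic. Rotating back, we find that $(P_e)$ is flat. This proves the claim.

The $I_s$-regular points are dense in $\mathcal Z_s$. Hence the tangent space at a smooth point of $\mathcal Z$ is stable under both $I_0$ and $I_s$. These two operators generate the algebra of quaternions.
\end{proof}

\section{Intersection cohomology of a flat connection}
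\label{s:IH}

\subsection{The intersection complex}
\label{ss:IC}

Let $(W,P)$ be a flat connection on $M$. For a chain $\si$ put $W_\si=(\prod_{F\in\si}P_F)W$. Let $u_F:W_\si\to W_{\si\cup F}$ be given by $P_F$, and let $v_F:W_{\si\cup F}\to W_\si$ be the inclusion. These are the spaces and maps that describe the intersection complex near a normal crossing \cite{CKS,KK}.

Introduce anticommuting variables $\theta_F$, and let $\theta_\si$ be their product over $\si$ in increasing order. Define two operators on $\oplus_\si A(\si)\theta_\si$. The operator $\rho_F$ is multiplication by $\theta_F$ combined with the projection $A(\si)\to A(\si\cup F)$. It is zero if $\si\cup F$ is not a chain. The Gysin operator $\gamma_F$ is $\partial/\partial\theta_F$ combined with the map $x_F:A(\si)\to A(\si-F)$.

Write $\{\,,\}$ for the anticommutator. We have $\{\rho_F,\gamma_F\}=x_F$, and all other anticommutators of these operators vanish. If $F,G$ are incomparable, then every product of $\rho_F$ or $\gamma_F$ with $\rho_G$ or $\gamma_G$ is zero. Put
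$$
C^k=\bigoplus_{2i+|\si|=k}A^i(\si)\theta_\si\otimes_\R W_\si,\qquad
D=\sum_F(\rho_F\otimes u_F+\gamma_F\otimes v_F).
$$
Then $D^2=\sum_Fx_F\otimes P_F=0$. We call $IH^\bullet(M,P)=H^\bullet(C,D)$ the {\it intersection cohomology} of the connection. It is a graded $A$-module in degrees $0,\dots,2n$. For the trivial connection of rank one it is $A\otimes\C$.

\subsection{Aomoto complexes}

In this subsection we suppose that every $P_F$ is either zero or invertible. This always holds in rank one. Flats with $P_F=0$, and chains of such flats, are called {\it resonant}.

For a chain $\si$ consider the complex $\mathcal G(\si)=\oplus_{\tau\supset\si}A(\tau)\theta_{\tau-\si}$ with the differential $\gamma=\sum_{F\notin\si}\gamma_F$. Let $OS(\si)$ be the kernel of $\gamma$ on $\oplus_{\tau\supset\si}A^0(\tau)\theta_{\tau-\si}$. The tropical Deligne resolution \cite{AP}, see also \cite{BDF}, says that the inclusion $OS(\si)\subset\mathcal G(\si)$ is a quasi-isomorphism and that $OS(\si)$ is the Orlik--Solomon space of the star of $\si$.

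Put $\mathcal T=\oplus_\si\mathcal G(\si)\otimes W$, where $\si$ runs over the resonant chains and the summand of $\si$ is shifted up in degree by $2|\si|$. Let $\omega=\sum_F\rho_F\otimes P_F$. Let $\res$ be the sum over the resonant $F$ of the maps $\partial/\partial\theta_F:\mathcal G(\si)\to\mathcal G(\si\cup F)$, which are the identity on each $A(\tau)$. By \eqref{flat}, the operators $\gamma,\omega,\res$ are anticommuting differentials. The {\it Aomoto complex} is the subcomplex
$$
\Big(\bigoplus_{\si\text{ resonant}}OS(\si)\otimes W,\ \omega+\res\Big)\ \subset\ (\mathcal T,\gamma+\omega+\res).
$$

\begin{thm}\label{t:Ao}
The cohomology of the Aomoto complex is canonically isomorphic to $IH^\bullet(M,P)$.
\end{thm}

\begin{proof}
The space $\mathcal T$ is the sum of the terms $A^i(\tau)\theta_{\tau-\si}\otimes W$. Filter it by $i+|\tau|+|\si|$. The associated graded differential is $\gamma$, so the inclusion of the Aomoto complex is a quasi-isomorphism.

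The terms in which $\tau$ contains no resonant flat form a subcomplex, equal to $(C,D)$. Filter the quotient $\mathcal T/C$ by $2i+|\tau|$. The associated graded differential is $\res$, which preserves $\tau$. For fixed $\tau$ we get a tensor product with one acyclic two-term factor for each resonant flat of $\tau$. So $\mathcal T/C$ is acyclic.
\end{proof}

\begin{rem}
Let $M$ be realized over $\C$. Blow up all edges of the projective arrangement and remove the nonresonant divisors. The result is an Orlik--Solomon manifold $X$ in the sense of \cite{FSV}, and iterated residues identify our Aomoto complex with theirs. Rescaling $P$ does not change $C$ up to isomorphism. So by \cite[Theorem 2.2 and Corollary 3.3]{FSV}, $IH^\bullet(M,P)$ is the cohomology of $X$ with coefficients in the local system of a generic multiple of $P$. This is also the intersection cohomology of the blow-up, cf.\ \cite{AV}. For residues that are neither zero nor invertible we do not prove, or use, a comparison with topology.
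\end{rem}

\subsection{The conjugate differential}

Now let $(W,P)$ be any semisimple flat connection, with a pluriharmonic metric. Fix one list, with $\xi_1=0$, that serves for all $P_F$. Then $P_FW$ is the first space of the standard leg of $P_F$, and so it has a metric.

Let $\si=\{F_1,\dots,F_k\}$ be a chain. By Lemma \ref{l:grid}, the map $v_{F_1}(\z):P_{F_1}W\to W$ intertwines the polynomials of $P_{F_2},\dots,P_{F_k}$ on these two Hermitian spaces. It is injective for small $\z$, so the polynomials on $P_{F_1}W$ again commute. Continuing in this way, we get a metric on $W_\si$. By Lemma \ref{l:grid}(i) it does not change when two consecutive $F_i$ are interchanged. So it depends only on $\si$.

Using these metrics, put
$$
D^c=\sum_F(\rho_F\otimes v_F^*-\gamma_F\otimes u_F^*).
$$

\begin{lem}\label{l:Dc}
We have $(D^c)^2=0$ and $\{D,D^c\}=0$.
\end{lem}

\begin{proof}
We have $D+\z D^c=\sum_F(\rho_F\otimes u_F(\z)+\gamma_F\otimes v_F(\z))$. In the square of this operator the terms with $F\neq G$ cancel, by Lemma \ref{l:grid}(ii) and the relations of Section \ref{ss:IC}. On the summand of $\si$ there remains $\sum_Fx_F\otimes X_F$, where $F$ runs over the flats for which $\si\cup F$ is a chain. Here $X_F=u_F(\z)v_F(\z)$ if $F\in\si$, and $X_F=v_F(\z)u_F(\z)$ otherwise.

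The map $\prod_{G\in\si}v_G(\z):W_\si\to W$ intertwines $X_F$ with $P_F(\z)$, and it is injective for small $\z$. The omitted $x_F$ vanish in $A(\si)$, and $\sum_Fx_F\otimes P_F(\z)=0$. Hence $(D+\z D^c)^2=0$.
\end{proof}

Define a sesquilinear form $B$ on $C$. The summands of different chains are orthogonal, and for $y\in A^i(\si)$,
$$
B(y\theta_\si\otimes w,\ y'\theta_\si\otimes w')=(-1)^i\deg(x_\si yy')\,(w,w').
$$
Directly from the definitions,
\begin{equation}\label{adj}
B(Dc,c')=-B(c,D^cc'),\qquad B(D^cc,c')=B(c,Dc').
\end{equation}
Neither $D^c$ nor $B$ depends on $\ell$.

\subsection{Hard Lefschetz theorem and Hodge--Riemann relations}

\begin{thm}\label{t:HL}
Let $(W,P)$ be a semisimple flat connection on a matroid $M$ of rank $n+1$. Every class in $IH^\bullet(M,P)$ has a representative annihilated by $D^c$. Evaluated on such representatives, $B$ defines perfect pairings
$$
IH^k(M,P)\times IH^{2n-k}(M,P)\to\C .
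$$
For every ample class $\ell$ and every $k\leq n$:
\begin{enumerate}
\item[(i)] the map $\ell^{n-k}:IH^k(M,P)\to IH^{2n-k}(M,P)$ is bijective;
\item[(ii)] $B(y,\ell^{n-k}y)>0$ for every nonzero $y\in IH^k(M,P)$ with $\ell^{n-k+1}y=0$.
\end{enumerate}
\end{thm}

Given Lemma \ref{l:Dc}, the argument follows the treatment of polarized Hodge--Lefschetz modules in \cite{GN}. K\"ahler identities on complexes of Chow rings of stars, with constant coefficients, also appear in \cite{W}.

\begin{proof}
Let $H$ act on $C^k$ by $k-n$. On the term $A^i(\si)$ this number is $2i-n_\si$. By Theorem \ref{t:AHK}, the operators $\ell,H$ extend to an $\mathfrak{sl}_2$-triple $\ell,H,\Lambda$ on $C$. Put $J=e^\ell e^{-\Lambda}e^\ell$. If $\Lambda c=0$ and $Hc=-mc$, then
$$
J\big(\ell^jc/j!\big)=(-1)^j\,\ell^{m-j}c/(m-j)!\,.
$$
So by Theorem \ref{t:AHK} the form $(c,c')=B(c,Jc')$ is Hermitian and positive definite.

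The operators $D$ and $D^c$ commute with $\ell$ and have degree one. Each of them is therefore a highest weight vector of weight one in $\End C$. For such a vector $X$ we have $J^{-1}XJ=[\Lambda,X]$. Now \eqref{adj} gives the K\"ahler identities
$$
D^*=-[\Lambda,D^c],\qquad (D^c)^*=[\Lambda,D].
$$
Applying $\operatorname{ad}\Lambda$ to the equality $\{D,D^c\}=0$, we get
$$
\Delta:=\{D,D^*\}=\{D^c,(D^c)^*\}.
$$
Moreover $[\ell,D^*]=-D^c$, so $[\ell,\Delta]=-\{D,D^c\}=0$. Since $\Delta$ commutes with $\ell$ and $H$, it commutes with $\Lambda$.

Thus $\ker\Delta\simeq IH^\bullet(M,P)$ is an $\mathfrak{sl}_2$-submodule of $C$, and it is annihilated by $D^c$. This gives the representatives and proves (i). By \eqref{adj}, the value of $B$ does not depend on the choice of representatives in $\ker D^c$. The pairing is perfect because $\ker\Delta$ is stable under $J$. Finally, if $c\in\ker\Delta$ represents the class $y$ in (ii), then $B(c,\ell^{n-k}c)=(n-k)!\,(c,c)>0$.
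\end{proof}

\begin{rem}
Semisimplicity is needed. Let $E=\{1,2\}$, $n=1$, and $P_1=-P_2=N$, where $N\neq0$ is a nilpotent operator on $\C^2$. Then $\ell:IH^0\to IH^2$ is a multiple of the natural map $\ker N\to\C^2/\im N$, which is zero.
\end{rem}

\subsection{Weighted matroids}

A connection of rank one is a system of weights $a_e$ with sum zero. For real weights the cohomology of the Aomoto complex also has a Hodge decomposition.

\begin{cor}
Let the weights $a_e$ be real. Give $x_F$ the type $(1,1)$. Give $\theta_F$ the type $(1,0)$ if $a_F>0$ and $(0,1)$ if $a_F<0$. Then
$$
IH^k(M,a)=\bigoplus_{p+q=k}IH^{p,q},
$$
where $IH^{p,q}$ consists of the classes of the elements of $\ker\Delta$ of type $(p,q)$. The map $\ell^{n-k}$ identifies $IH^{p,q}$ with $IH^{n-q,n-p}$ for $k=p+q\leq n$.
\end{cor}

\begin{proof}
Only flats with $a_F\ne0$ occur in $C$. For them $u_F=a_F$ and $v_F=1$. On a one-dimensional space $Q_F=0$, so $v_Fv_F^*=u_F^*u_F$. This gives $v_F^*=|a_F|$ and $u_F^*=\operatorname{sign}a_F$. Hence
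$$
\tfrac12(D+D^c)=\sum_{a_F>0}a_F\rho_F+\sum_{a_F<0}\gamma_F
$$
has type $(1,0)$. Likewise $\frac12(D-D^c)$ has type $(0,1)$. The space $\ker\Delta$ is the common kernel of these two operators and their adjoints, so it is bigraded.
\end{proof}

\section{Semisimplicity along a flat}
\label{s:near}

Let $(W,P)$ be a flat connection, $F$ a flat, $\lambda\in\C$ and $k\geq1$. Put $N=P_F-\lambda$ and
$$
T=(\ker N\cap\im N^{k-1})/(\ker N\cap\im N^k).
$$
This is the multiplicity space of the Jordan blocks of $P_F$ with size $k$ and eigenvalue $\lambda$. Equivalently, it is a primitive part of the graded space of the monodromy filtration. The residues $P_G$ with $G$ comparable to $F$ act on $T$.

\begin{thm}\label{t:near}
If the connection is semisimple, then $T$ is a semisimple module over these residues. In particular, if $P_F$ is diagonalizable, then $W$ is a semisimple module over them.
\end{thm}

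\begin{proof}
Take a pluriharmonic metric and a list for $P_F$ with $\xi_1=\dots=\xi_{k+1}=\lambda$. Put $\lambda(\z)=\lambda-\z^2\bar\lambda$. By \eqref{leg}, a standard leg with this list gives a complex, as in \cite{Na},
$$
W_k\xrightarrow{\ a(\z)\ }W_{k-1}\oplus W_{k+1}\xrightarrow{\ b(\z)\ }W_k,
$$
where $a(\z)w=(v(\z)w,u(\z)w)$ and $b(\z)(y,z)=u(\z)y-v(\z)z$. For small $\z$ the first map is injective and the second is surjective. At $\z=0$ the middle cohomology is $\{y\in W_{k-1}\,|\,Ny\in W_{k+1}\}/W_k\simeq T$.

We have $a(\z)=a-\z b^*$ and $b(\z)=b+\z a^*$. So the space $\ker a^*\cap\ker b$ is the orthogonal complement of $\im a(\z)$ in $\ker b(\z)$, for every small $\z$. We identify the cohomology with this space. A map of complexes then acts on cohomology by restriction followed by orthogonal projection.

Let $G\neq F$ be comparable with $F$, and take the spaces $W_{ij}$ of Lemma \ref{l:grid} for $P_F,P_G$. Apply the construction above to the leg $(W_{ij})_i$ for each $j$. We get Hermitian spaces $T_0=T,T_1,\dots$, and the maps $u'(\z),v'(\z)$ induce maps between them. The induced maps have the form $\bar u+\z\bar v^*$ and $\bar v-\z\bar u^*$, and they satisfy \eqref{leg}. So they form a leg on $T$. By Lemma \ref{l:rec} its polynomial is the polynomial $\bar P_G(\z)=\bar P_G+\z\bar Q_G-\z^2\bar P_G^*$ of the operator $\bar P_G$ induced on $T$, with the trivial filtration.

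Embed the spaces $W_{i0}$ in $W$ by $v(\z)^i$. Then the operators $P_G(\z)$ with $G$ comparable to $F$, including $G=F$, act on the complex with $j=0$. For $G\neq F$ they induce $\bar P_G(\z)$. By \eqref{tri} and \eqref{leg}, the operator $P_F(\z)-\lambda(\z)$ sends $(y,z)\in\ker b(\z)$ to
$$
\big(v(\z)u(\z)y,\ u(\z)v(\z)z\big)=a(\z)u(\z)y.
$$
So $P_F(\z)$ induces the scalar $\lambda(\z)$. The relation $\sum_Gc_{FG}P_G(\z)=0$ now gives
$$
\sum_{G\neq F}c_{FG}\bar P_G(\z)=-c_{FF}\lambda(\z),
\qquad\text{and so}\qquad
\sum_{G\neq F}c_{FG}\bar Q_G=0 .
$$
The sums are over the flats comparable with $F$, and their coefficients are positive. By Lemma \ref{l:star}, $T$ is semisimple.
\end{proof}

\begin{thebibliography}{HHM}

\bibitem[AHK]{AHK} K.\,Adiprasito, J.\,Huh, E.\,Katz, {\it Hodge theory for combinatorial geometries}, Ann. of Math. {\bf 188} (2018), 381--452.

\bibitem[AG]{AG} L.\,\'Alvarez-C\'onsul, O.\,Garc\'{\i}a-Prada, {\it Hitchin--Kobayashi correspondence, quivers, and vortices}, Comm. Math. Phys. {\bf 238} (2003), 1--33.

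\bibitem[AP]{AP} O.\,Amini, M.\,Piquerez, {\it Homological smoothness and Deligne resolution for tropical fans}, arXiv:2405.05718.

\bibitem[ADH]{ADH} F.\,Ardila, G.\,Denham, J.\,Huh, {\it Lagrangian geometry of matroids}, J. Amer. Math. Soc. {\bf 36} (2023), 727--794.

\bibitem[AV]{AV} D.\,Arinkin, A.\,Varchenko, {\it Intersection cohomology of a rank one local system on the complement of a hyperplane-like divisor}, arXiv:1106.5732.

\bibitem[BDF]{BDF} C.\,Bibby, G.\,Denham, E.\,M.\,Feichtner, {\it A Leray model for the Orlik--Solomon algebra}, Int. Math. Res. Not. (2022).

\bibitem[BP]{BP} M.\,de Borbon, D.\,Panov, {\it The Hirzebruch quadratic form of a hyperplane arrangement and flat logarithmic connections}, arXiv:2601.15430.

\bibitem[CKS]{CKS} E.\,Cattani, A.\,Kaplan, W.\,Schmid, {\it $L^2$ and intersection cohomologies for a polarizable variation of Hodge structure}, Invent. Math. {\bf 87} (1987), 217--252.

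\bibitem[Co]{Co} K.\,Corlette, {\it Flat $G$-bundles with canonical metrics}, J. Differential Geom. {\bf 28} (1988), 361--382.

\bibitem[CB]{CB} W.\,Crawley-Boevey, {\it On matrices in prescribed conjugacy classes with no common invariant subspace and sum zero}, Duke Math. J. {\bf 118} (2003), 339--352.

\bibitem[FSV]{FSV} M.\,Falk, V.\,Schechtman, A.\,Varchenko, {\it BGG resolutions via configuration spaces}, J. \'Ec. polytech. Math. {\bf 1} (2014), 225--245.

\bibitem[FY]{FY} L.\,Fredrickson, A.\,Yae, {\it Hyperk\"ahler degenerations from parabolic $SL(2,\C)$-Higgs bundles moduli spaces on the punctured sphere to hyperpolygon spaces}, arXiv:2601.10656.

\bibitem[GN]{GN} F.\,Guill\'en, V.\,Navarro Aznar, {\it Sur le th\'eor\`eme local des cycles invariants}, Duke Math. J. {\bf 61} (1990), 133--155.

\bibitem[HHM]{HHM} L.\,Heller, S.\,Heller, C.\,Meneses, {\it Semiclassical limits of strongly parabolic Higgs bundles and hyperpolygon spaces}, arXiv:2512.24236.

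\bibitem[Ka]{Ka} M.\,Kashiwara, {\it Semisimple holonomic $\mathcal D$-modules}, in: Topological field theory, primitive forms and related topics, Progr. Math. {\bf 160} (1998), 267--271.

\bibitem[KK]{KK} M.\,Kashiwara, T.\,Kawai, {\it The Poincar\'e lemma for variations of polarized Hodge structure}, Publ. RIMS {\bf 23} (1987), 345--407.

\bibitem[KV]{KV} S.\,Khoroshkin, A.\,Varchenko, {\it Quiver $D$-modules and homology of local systems over an arrangement of hyperplanes}, arXiv:math/0510451.

\bibitem[Ki]{Ki} A.\,King, {\it Moduli of representations of finite-dimensional algebras}, Quart. J. Math. Oxford {\bf 45} (1994), 515--530.

\bibitem[KS]{KS} P.\,Kobak, A.\,Swann, {\it Classical nilpotent orbits as hyperk\"ahler quotients}, Internat. J. Math. {\bf 7} (1996), 193--210.

\bibitem[M1]{M1} T.\,Mochizuki, {\it Asymptotic behaviour of tame harmonic bundles and an application to pure twistor $D$-modules}, Mem. Amer. Math. Soc. {\bf 185} (2007).

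\bibitem[M2]{M2} T.\,Mochizuki, {\it Kobayashi--Hitchin correspondence for tame harmonic bundles II}, Geom. Topol. {\bf 13} (2009), 359--455.

\bibitem[Na]{Na} H.\,Nakajima, {\it Instantons on ALE spaces, quiver varieties, and Kac--Moody algebras}, Duke Math. J. {\bf 76} (1994), 365--416.

\bibitem[Ne]{Ne} N.\,Nekrasov, {\it BPS/CFT correspondence II: instantons at crossroads, moduli and compactness theorem}, Adv. Theor. Math. Phys. {\bf 21} (2017), 503--583.

\bibitem[Sa]{Sa} C.\,Sabbah, {\it Polarizable twistor $\mathcal D$-modules}, Ast\'erisque {\bf 300} (2005).

\bibitem[Si]{Si} C.\,Simpson, {\it Higgs bundles and local systems}, Publ. Math. IH\'ES {\bf 75} (1992), 5--95.

\bibitem[W]{W} Y.\,Wang, {\it Positivity of the $g$-polynomial}, arXiv:2612.50611.

\end{thebibliography}

\end{document}
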